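\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corl}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{On Colorings of Non-Uniform Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the first polynomial lower bound for the non-uniform Property~B problem of Erd\H{o}s. For every $r\geq2$, a hypergraph $H$ is $r$-colorable whenever
\[
    \sum_{e\in E(H)} r^{1-|e|}\,|e|^{-1/16}\leq\frac1{50}.
\]
In particular, if $H$ is not two-colorable and all its edges have at least $n$ vertices, then a random two-coloring has $\Omega(n^{1/16})$ monochromatic edges in expectation. The previous bound was $\Omega(\log n)$, and no bound better than $O(n^2)$ is possible. The proof consists of a cleaning phase and a continuous trace nibble, during which a single potential controls the degrees in all layers of the residual hypergraph. Since short cycles are allowed, these degrees need not concentrate. We offset their fluctuations by giving the nibble an explicit negative correlation.
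\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the main result}
A hypergraph is \textbf{$r$-colorable} if its vertices can be colored with $r$ colors so that no edge is monochromatic. Two-colorability is also known as \textbf{Property~B}. In a uniformly random $r$-coloring of $H$, the expected number of monochromatic edges is
\[
    q_r(H)=\sum_{e\in E(H)}r^{1-|e|},
\]
so $H$ is $r$-colorable if $q_r(H)<1$. Let $f_r(n)$ be the infimum of $q_r(H)$ over all hypergraphs $H$ that are not $r$-colorable and whose edges all have size at least $n$. A random construction of Erd\H{o}s~\cite{E64} gives $f_2(n)=O(n^2)$, and the same argument gives $f_r(n)=O_r(n^2)$; see the survey~\cite{RC20}.

If all edges have size exactly $n$, then polynomial lower bounds have long been available. Beck~\cite{B78} proved that an $n$-uniform hypergraph with $q_2(H)\leq n^{1/3-o(1)}$ is two-colorable. Radhakrishnan and Srinivasan~\cite{RS00} raised the bound to $\Omega(\sqrt{n/\log n})$, and Cherkashin and Kozik~\cite{CK15} gave a short proof that extends to more colors.

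Much less is known when the edge sizes vary. Erd\H{o}s~\cite{E63} asked in 1963 whether $f_2(n)$ is unbounded, a question taken up again by Erd\H{o}s and Lov\'asz~\cite{EL75}. Beck~\cite{B78} answered it by proving $f_2(n)=\Omega(\log^*n)$. Forty years later, Duraj, Gutowski and Kozik~\cite{DGK18} showed that
\[
    f_2(n)=\Omega(\log n),
\]
and Radhakrishnan and Srinivasan~\cite{RS21} found a simpler proof of this estimate. Shabanov~\cite{S15} obtained a polynomial bound for hypergraphs without short cycles. In general, however, the two bounds on $f_2(n)$ have remained exponentially far apart, and it has been open whether $f_2$ grows polynomially.

We show that it does, for any number of colors.

\begin{theo}\label{thm:main}
Let $r\geq2$ be an integer, and let $H$ be a finite hypergraph with nonempty edges. If
\[
    \sum_{e\in E(H)} r^{1-|e|}\,|e|^{-1/16}\leq\frac1{50},
\]
then $H$ is $r$-colorable. Consequently $f_r(n)\geq n^{1/16}/50$ for all $n$, and $\log f_r(n)=\Theta(\log n)$ as $n\to\infty$ for every fixed $r$.
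\end{theo}

The hypothesis discounts each edge according to its own size, so the theorem is stronger than the bound on $f_r(n)$. We do not determine the correct exponent, and for uniform hypergraphs the results cited above are better than Theorem~\ref{thm:main}.

\subsection{Basic definitions and notation}
Fix a finite vertex set $V$. A \textbf{state} is a vector $p\in[0,1]^V$, where $p_v$ is thought of as the probability that $v$ will be red rather than blue. The states in $\{0,1\}^V$ are the red--blue colorings. A vertex $v$ is \textbf{free} if $0<p_v<1$. We write $\psi_v=p_v(1-p_v)$ and $\partial_v=\partial/\partial p_v$.

A \textbf{constraint} $e$ is a set of vertices together with a sign $\sigma_e\in\{+1,-1\}$. A red constraint ($\sigma_e=+1$) forbids its vertices from all being red, and a blue constraint ($\sigma_e=-1$) forbids them from all being blue. For $v\in e$, put
\[
    a_{e,v}=\begin{cases}p_v,&\sigma_e=+1,\\ 1-p_v,&\sigma_e=-1,\end{cases}
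    \qquad\qquad b_{e,v}=1-a_{e,v}.
\]
The \textbf{weight} and the \textbf{size} of $e$ at the state $p$ are
\[
    w_e=\prod_{v\in e}a_{e,v}
    \qquad\text{and}\qquad
    s_e=1+\sum_{v\in e}b_{e,v}.
\]
We denote by $w_{e-v}$ and $w_{e-u-v}$ the product defining $w_e$ with the indicated factors omitted. Since $\psi_v=a_{e,v}b_{e,v}$, we have
\begin{equation}\label{eq:basic}
    \psi_v\,w_{e-v}=b_{e,v}\,w_e.
\end{equation}
A constraint is \textbf{alive} if $w_e>0$ and \textbf{dead} otherwise. Thus a coloring satisfies $e$ exactly when $e$ is dead, and a dead constraint stays dead if only free coordinates are changed. If $e$ is alive, then $b_{e,v}=0$ for every non-free $v\in e$. The \textbf{trace} of an alive constraint is its set of free vertices. A \textbf{cost function} is a nonnegative linear combination of weights of constraints.

Let $\C$ be a finite family of constraints and let $t\in(0,\infty)^{\C}$ be a vector of \textbf{multipliers}. For vertices $u\neq v$ and a constraint $e\in\C$, define
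\[
    d_v=\sum_{e\in\C:\,v\in e}t_ew_{e-v},\qquad
    T_{uv}=\sum_{e\in\C:\,u,v\in e}t_ew_{e-u-v},\qquad
    D_e=\sum_{v\in e}b_{e,v}d_v.
\]
We call $d_v$ the \textbf{degree} of $v$. If all free vertices have $p_v=1/2$, then a trace with $k$ vertices contributes $2^{1-k}t_e$ to the degree of each of them. So $d_v$ is a weighted sum of the degrees of $v$ in the layers of the trace hypergraph. By \eqref{eq:basic}, the second moment of the degrees is
\begin{equation}\label{eq:Q}
    Q:=\sum_{v\in V}\psi_vd_v^2=\sum_{e\in\C}t_ew_eD_e.
\end{equation}
Given also a cost function $F$, we use the two potentials
\begin{gather*}
    L(p)=F+\sum_{e\in\C}w_es_e^{-1/16},\\
    \Phi(p,t)=F+Q+P,\qquad\text{where}\quad P=\sum_{e\in\C}w_e\,t_e^{-1/3}s_e^{-1/12}.
\end{gather*}
Note that $\Phi$ does not depend on the multipliers of dead constraints.

For symmetric matrices, $\langle A,B\rangle=\sum_{u,v}A_{uv}B_{uv}$, and $A\preceq B$ means that $B-A$ is positive semidefinite. We use the fact that $\langle A,B\rangle\geq0$ whenever $A,B\succeq0$.

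\subsection{Proof overview}
For two colors, each edge of $H$ gives one red and one blue constraint. We start from the state $p\equiv1/2$, at which the hypothesis says that $L$ is small.

\emph{Initial cleaning.} The hypothesis gives no useful bound on $Q$, because the weight may be concentrated on few vertices. In that case, however, moving two vertices of a common constraint in opposite directions lowers the weight faster than it lowers the sizes. We therefore pass to a state minimizing $L$, and show that there
\[
    Q\leq6L^2\qquad\text{for the multipliers }t_e=s_e^{-1/16}.
\]
It follows that $\Phi$ is small as well.

\emph{Trace nibble.} One nibble is a small mean-zero random perturbation of the free coordinates. If the coordinates move independently, with variances proportional to $\psi_v$, then $\Phi$ changes in three ways. Vertices become less free, which decreases $Q$. Traces shrink, which increases $P$. Finally the degrees fluctuate, which increases $Q$ at a rate of at most
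\[
    Y=\sum_{u\neq v}\psi_u\psi_vT_{uv}^2.
\]
For optimal multipliers, the first effect is more than twice the second. The third can be far larger than both. To cancel it, we correlate vertices of a common constraint negatively. Every constraint forbids a single color, so such a correlation lowers the expected weights of all constraints, whatever their sizes. We give an explicit covariance matrix for which this gain pays for $Y$.

\emph{Reaching a coloring.} The potential can thus be lowered for as long as some constraint is alive. On the other hand, $\Phi\geq1/8$ whenever a constraint has weight $1/2$, so a nibble that starts below $1/8$ never comes close to violating a constraint. Rather than iterate, we take a minimizer of $\Phi$ and conclude that all its constraints are dead. The cost function is carried along at no extra effort and is used to handle three colors.

\subsection{Relation to prior work}
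The plan of the proof loosely resembles the work of Yu and Zhang~\cite{YZ26} on independent sets in uncrowded hypergraphs, which sharpens a theorem of Ajtai, Koml\'os, Pintz, Spencer and Szemer\'edi~\cite{AKPSS82}. They first clean the hypergraph, at no loss in their main potential, to turn an assumption about averages into control of the degrees. They then run a nibble on a trace hypergraph with edges of many sizes, follow the normalized degrees of all layers together, and preserve a scale-invariant quantity throughout. Our potentials $L$ and $\Phi$ play the corresponding roles. We use none of their lemmas. In their setting the absence of short cycles makes the degrees concentrate, and our correlated step is a substitute for that assumption.

The bounds in \cite{B78,DGK18,RS21} come from random recoloring. There, repairing the short edges can make a long edge more likely to be monochromatic, by a factor exponential in the number of repairs. Negatively correlated steps have no such side effect.

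Several other ingredients have precedents. The use of $\sum_ew_e$ as a potential goes back to Erd\H{o}s and Selfridge~\cite{ES73}, and Erd\H{o}s~\cite{E69} used balanced colorings to gain on hypergraphs with few vertices. Moving pairs of coordinates in opposite directions is the basis of pipage rounding~\cite{AS04}. Fractional colorings, random steps with a designed covariance, and second-order analysis of a regularized potential are tools from discrepancy theory; see Beck and Fiala~\cite{BF81}, Bansal~\cite{Ba10}, and Pesenti and Vladu~\cite{PV23}. The norm bound in Lemma~\ref{lem:covariance} is an instance of the Schur test.

\subsection{Structure of the paper}
Section~\ref{sec:lemmas} contains the derivative estimates, the covariance matrix, the one-step nibble lemma and the cleaning lemma. In Section~\ref{sec:proof} we combine them into a statement about red and blue constraints and deduce Theorem~\ref{thm:main}. Section~\ref{sec:remarks} gives a further consequence and an open problem.

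\section{Auxiliary lemmas}\label{sec:lemmas}

Throughout this section $\C$ and $F$ are fixed. We begin with the derivatives of a single term of $L$ or $P$. The case $\gamma=0$ covers the terms of $F$.

\begin{lemma}\label{lem:derivatives}
Let $e$ be a constraint, let $0\leq\gamma\leq1$, and put $h=w_es_e^{-\gamma}$. At every state, the following hold for all distinct $u,v\in e$.
\begin{enumerate}
    \item $w_{e-v}s_e^{-\gamma}\leq\sigma_e\,\partial_vh\leq(1+\gamma)\,w_{e-v}s_e^{-\gamma}$.
    \item $\partial_u\partial_vh\geq w_{e-u-v}s_e^{-\gamma}$.
    \item $\partial_v^2h\geq0$, and $\frac12\sum_{z\in e}\psi_z\,\partial_z^2h\leq\gamma(1-s_e^{-2})\,h$.
\end{enumerate}
Parts \textup{(1)} and \textup{(3)} also hold when $|e|=1$.
\end{lemma}

\begin{proof}
We have $\partial_vw_e=\sigma_ew_{e-v}$ and $\partial_vs_e=-\sigma_e$. Since $\sigma_e^2=1$, it follows that
\begin{align*}
    \sigma_e\,\partial_vh&=s_e^{-\gamma}\left(w_{e-v}+\frac{\gamma w_e}{s_e}\right),\\
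    \partial_u\partial_vh&=s_e^{-\gamma}\left(w_{e-u-v}+\frac{\gamma(w_{e-u}+w_{e-v})}{s_e}+\frac{\gamma(\gamma+1)w_e}{s_e^2}\right),\\
    \partial_v^2h&=s_e^{-\gamma}\left(\frac{2\gamma w_{e-v}}{s_e}+\frac{\gamma(\gamma+1)w_e}{s_e^2}\right).
\end{align*}
As $w_e\leq w_{e-v}$ and $s_e\geq1$, this gives (1), (2) and the first half of (3). For the second half, \eqref{eq:basic} gives $\sum_{z\in e}\psi_zw_{e-z}=(s_e-1)w_e$, and $\sum_{z\in e}\psi_z\leq s_e-1$. Hence
\[
    \frac12\sum_{z\in e}\psi_z\,\partial_z^2h
    \leq\gamma h\,\frac{s_e-1}{s_e}\left(1+\frac{\gamma+1}{2s_e}\right)
    \leq\gamma(1-s_e^{-2})\,h.\qedhere
\]
\end{proof}

Next we check that small potentials keep every constraint far from being violated.

\begin{lemma}\label{lem:barrier}
Let $e\in\C$. If $w_e\geq1/2$, then $L(p)\geq1/4$. If $w_e=1/2$, then $\Phi(p,t)\geq1/8$ for all multipliers $t$.
\end{lemma}

\begin{proof}
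We have
\[
    1-\sum_{v\in e}b_{e,v}\leq w_e\leq\exp\Bigl(-\sum_{v\in e}b_{e,v}\Bigr).
\]
So $w_e\geq1/2$ implies $s_e\leq2$, and the term of $e$ in $L$ is at least $1/4$. Now let $w_e=1/2$, so that also $\sum_{v\in e}b_{e,v}\geq1/2$. If $t_e\leq1$, then the term of $e$ in $P$ is at least $1/4$. If $t_e\geq1$, then $d_v\geq w_{e-v}\geq1/2$ for all $v\in e$. Thus $D_e\geq1/4$, and \eqref{eq:Q} gives $Q\geq t_ew_eD_e\geq1/8$.
\end{proof}

We now construct the correlation used in the nibble. Fix $(p,t)$ such that some constraint of $\C$ is alive and $w_e<1$ for all $e\in\C$. Let $\mathcal A\subseteq\C$ be the set of alive constraints and let $U$ be the union of their traces. Each $e\in\mathcal A$ has a nonempty trace, so $D_e>0$. Also $d_v>0$ for all $v\in U$. A dead constraint has a zero factor at a non-free vertex, so it contributes nothing to $d_v$ or $T_{uv}$ when $u,v$ are free.

Let $\Psi$ be the diagonal $U\times U$ matrix with entries $\psi_v$. For $u,v\in U$, possibly equal, put
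\begin{equation}\label{eq:M}
    M_{uv}=\sum_{e\in\mathcal A:\,u,v\in e}\frac{t_ew_e}{a_{e,u}\,a_{e,v}\,D_e},
\end{equation}
and for distinct $u,v\in U$ put
\[
    G_{uv}=\sum_{e\in\mathcal A:\,u,v\in e}t_ew_{e-u-v}D_e.
\]

\begin{lemma}\label{lem:covariance}
The matrix $M$ has nonnegative entries and the following properties.
\begin{enumerate}
    \item $0\preceq\Psi M\Psi\preceq\Psi$.
    \item $\sum_{u\in U}M_{uv}\psi_ud_u=d_v$ for every $v\in U$.
    \item $M_{uv}G_{uv}\geq T_{uv}^2$ for all distinct $u,v\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\psi_v/a_{e,v}=b_{e,v}$, every $y\in\R^U$ satisfies
\[
    y^{\mathsf T}\Psi M\Psi y=\sum_{e\in\mathcal A}\frac{t_ew_e}{D_e}\Bigl(\sum_{v\in e\cap U}b_{e,v}y_v\Bigr)^2\geq0.
\]
By the Cauchy--Schwarz inequality, the square is at most $D_e\sum_{v\in e\cap U}b_{e,v}y_v^2/d_v$. Using \eqref{eq:basic}, we get
\[
    y^{\mathsf T}\Psi M\Psi y\leq\sum_{v\in U}\frac{y_v^2}{d_v}\sum_{e\in\mathcal A:\,v\in e}t_ew_eb_{e,v}=\sum_{v\in U}\psi_vy_v^2,
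\]
which proves (1). For (2),
\[
    \sum_{u\in U}M_{uv}\psi_ud_u
    =\sum_{e\in\mathcal A:\,v\in e}\frac{t_ew_{e-v}}{D_e}\sum_{u\in e\cap U}b_{e,u}d_u=d_v.
\]
Finally, for $u\neq v$ the summand in \eqref{eq:M} equals $t_ew_{e-u-v}/D_e$, so (3) is another application of the Cauchy--Schwarz inequality.
\end{proof}

The following one-step nibble lemma is the heart of the proof.

\begin{lemma}\label{lem:nibble}
Suppose that at the state $p$ some constraint of $\C$ is alive and $w_e<1$ for all $e\in\C$. Then, for any multipliers $t$, the value $\Phi(p,t)$ can be strictly decreased by an arbitrarily small change of $t$ and of the free coordinates of $p$.
\end{lemma}

\begin{proof}
Suppose not, and keep the notation introduced before Lemma~\ref{lem:covariance}. Then $\partial\Phi/\partial t_e=0$ for all $e\in\mathcal A$, and the Hessian $\nabla^2\Phi$ with respect to $(p_v)_{v\in U}$, with $t$ held fixed, is positive semidefinite.

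\smallskip
\emph{The multipliers.} By \eqref{eq:basic}, we have $\partial Q/\partial t_e=2\sum_{v\in e}\psi_vd_vw_{e-v}=2w_eD_e$. So the condition $\partial\Phi/\partial t_e=0$ reads
\begin{equation}\label{eq:stationary}
    t_e^{-1/3}s_e^{-1/12}=6\,t_eD_e\qquad(e\in\mathcal A).
\end{equation}
Multiplying by $w_e$ and summing, we obtain from \eqref{eq:Q} that
\begin{equation}\label{eq:P6Q}
    P=6Q>0.
\end{equation}

\smallskip
\emph{The Hessian.} Define a positive semidefinite $U\times U$ matrix $B$ by
\[
    B_{uv}=\sum_{z\in V}\psi_z\,(\partial_ud_z)(\partial_vd_z),
\]
and write $\frac12\nabla^2\Phi=B+K$. The degree $d_z$ is multilinear in $p$ and does not depend on $p_z$. Since $\partial_v^2\psi_v=-2$ and $\partial_v^2F=0$, the diagonal entries of $K$ are
\begin{equation}\label{eq:diagonal}
    K_{vv}=g_v-d_v^2,\qquad\text{where}\quad g_v=\tfrac12\partial_v^2P.
\end{equation}
By Lemma~\ref{lem:derivatives}(3) and \eqref{eq:P6Q},
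\begin{equation}\label{eq:growth}
    g_v\geq0\qquad\text{and}\qquad\sum_{v\in U}\psi_vg_v<\frac P{12}=\frac Q2.
\end{equation}

Now let $u,v\in U$ be distinct. Differentiating $Q=\sum_z\psi_zd_z^2$ twice gives
\[
    \tfrac12\partial_u\partial_vQ-B_{uv}
    =\sum_{z\neq u,v}\psi_zd_z\,\partial_u\partial_vd_z
    +(1-2p_u)\,d_u\,\partial_vd_u+(1-2p_v)\,d_v\,\partial_ud_v.
\]
In the rest of this paragraph, sums over $e$ run over the alive constraints containing both $u$ and $v$. By \eqref{eq:basic}, the sum over $z$ equals
\[
    \sum_et_ew_{e-u-v}\bigl(D_e-b_{e,u}d_u-b_{e,v}d_v\bigr).
\]
Moreover,
\[
    \partial_ud_v=\partial_vd_u=\sum_e\sigma_et_ew_{e-u-v}
    \qquad\text{and}\qquad
    \sigma_e(1-2p_v)=b_{e,v}-a_{e,v},
\]
and likewise with $u$ in place of $v$. Therefore
\[
    \tfrac12\partial_u\partial_vQ-B_{uv}
    =\sum_et_ew_{e-u-v}\bigl(D_e-a_{e,u}d_u-a_{e,v}d_v\bigr)
    \geq G_{uv}-2d_ud_v,
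\]
where we used $\sum_et_ew_{e-u-v}a_{e,u}=\sum_et_ew_{e-v}\leq d_v$ and the symmetric inequality. By Lemma~\ref{lem:derivatives}(2) and \eqref{eq:stationary}, we also have $\partial_u\partial_vF\geq0$ and
\[
    \tfrac12\partial_u\partial_vP\geq\tfrac12\sum_ew_{e-u-v}\,t_e^{-1/3}s_e^{-1/12}=3G_{uv}.
\]
Altogether,
\begin{equation}\label{eq:offdiagonal}
    K_{uv}\geq4G_{uv}-2d_ud_v\qquad(u\neq v).
\end{equation}

\smallskip
\emph{The correlated step.} We test the Hessian against the covariance matrix
\[
    C=\Psi-\tfrac14\Psi M\Psi.
\]
Lemma~\ref{lem:covariance}(1) gives $0\preceq C\preceq\Psi$, and hence
\begin{equation}\label{eq:test}
    \langle C,B\rangle+\langle C,K\rangle\geq0.
\end{equation}
Let $Y=\sum_{u\neq v}\psi_u\psi_vT_{uv}^2$, where here and below $u$ and $v$ range over $U$. For $u\in U$, the quantity $\psi_z(\partial_ud_z)^2$ vanishes unless $z\in U\setminus\{u\}$, in which case it is at most $\psi_zT_{uz}^2$. Since $B\succeq0$ and $C\preceq\Psi$, it follows that
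\begin{equation}\label{eq:fluctuation}
    \langle C,B\rangle\leq\langle\Psi,B\rangle\leq Y.
\end{equation}

Put $m_v=\psi_vM_{vv}\geq0$, so that $C_{vv}=\psi_v(1-m_v/4)$. By \eqref{eq:diagonal} and \eqref{eq:growth},
\[
    \sum_vC_{vv}K_{vv}<\frac Q2-\sum_v\left(1-\frac{m_v}4\right)\psi_vd_v^2.
\]
The off-diagonal entries $C_{uv}=-\frac14\psi_u\psi_vM_{uv}$ are nonpositive. So \eqref{eq:offdiagonal}, followed by parts (3) and (2) of Lemma~\ref{lem:covariance}, yields
\begin{align*}
    \sum_{u\neq v}C_{uv}K_{uv}
    &\leq-\sum_{u\neq v}\psi_u\psi_vM_{uv}G_{uv}+\frac12\sum_{u\neq v}\psi_u\psi_vM_{uv}d_ud_v\\
    &\leq-Y+\frac12\sum_v(1-m_v)\psi_vd_v^2.
\end{align*}
Adding the last two estimates and using $\sum_{v\in U}\psi_vd_v^2=Q$, we find
\[
    \langle C,K\rangle<\frac Q2-Y-\sum_v\left(\frac12+\frac{m_v}4\right)\psi_vd_v^2\leq-Y.
\]
Together with \eqref{eq:fluctuation}, this contradicts \eqref{eq:test}.
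\end{proof}

It remains to show that the cleaning phase brings the degrees under control.

\begin{lemma}\label{lem:cleaning}
Let $p$ minimize $L$ over $[0,1]^V$, and choose the multipliers $t_e=s_e(p)^{-1/16}$. Then $Q\leq6L(p)^2$.
\end{lemma}

\begin{proof}
Write $L=L(p)$. We first show that
\begin{equation}\label{eq:maxdegree}
    d_v\leq5L\qquad\text{for every free vertex }v.
\end{equation}
By the symmetry between the colors, we may assume that $p_v\leq1/2$. Write $\partial_vL=X^+-X^-$, where $X^+$ comes from the red terms of $L$ and $X^-$ from the blue terms, including those of $F$. By Lemma~\ref{lem:derivatives}(1), we have $d_v\leq X^++X^-$. Every blue constraint containing $v$ has $w_{e-v}\leq2w_e$, so the same lemma gives $X^-\leq\frac{17}8L$. Since $v$ is free, $X^+=X^-$, and \eqref{eq:maxdegree} follows.

Let $N$ be the Hessian of $L$ with respect to the free coordinates. It is positive semidefinite. Parts (2) and (3) of Lemma~\ref{lem:derivatives} show that, for distinct free vertices $u,v$,
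\begin{equation}\label{eq:codegree}
    T_{uv}\leq N_{uv}\leq\sqrt{N_{uu}N_{vv}},
    \qquad\text{and that}\qquad
    \sum_{v\text{ free}}\psi_vN_{vv}\leq\frac L8.
\end{equation}
Expand $D_e^2$ and apply \eqref{eq:basic}. With $u$ and $v$ ranging over the free vertices, \eqref{eq:maxdegree} and \eqref{eq:codegree} give
\begin{align*}
    \sum_{e\in\C}t_ew_eD_e^2
    &\leq\sum_v\psi_vd_v^3+\sum_{u\neq v}\psi_u\psi_vd_ud_vT_{uv}\\
    &\leq5LQ+\Bigl(\sum_v\psi_vd_v\sqrt{N_{vv}}\Bigr)^2\\
    &\leq5LQ+Q\sum_v\psi_vN_{vv}\leq6LQ.
\end{align*}
Finally, $\sum_{e\in\C}t_ew_e\leq L$, so \eqref{eq:Q} and the Cauchy--Schwarz inequality give
\[
    Q^2\leq L\sum_{e\in\C}t_ew_eD_e^2\leq6L^2Q.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We deduce the theorem from a statement about arbitrary families of red and blue constraints.

\begin{prop}\label{prop:main}
Let $\C$ be a finite family of constraints and let $F$ be a cost function. Suppose that a state $p^0$ satisfies $L(p^0)\leq1/20$. Then there is a coloring $x\in\{0,1\}^V$ that satisfies every constraint of $\C$ and has $F(x)\leq2L(p^0)$.
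\end{prop}

The proposition is proved in the next two subsections.

\subsection*{Initial cleaning}
Let $p^1$ minimize the continuous function $L$ over $[0,1]^V$, and put $t_e^1=s_e(p^1)^{-1/16}$. Since $L(p^1)\leq1/20$, Lemma~\ref{lem:barrier} shows that $p^1$ belongs to the compact set
\[
    \Omega=\bigl\{p\in[0,1]^V:\ w_e(p)\leq1/2\text{ for all }e\in\C\bigr\}.
\]
As $\frac1{48}-\frac1{12}=-\frac1{16}$, we have $F+P=L$ at $(p^1,t^1)$. Lemma~\ref{lem:cleaning} now gives
\begin{equation}\label{eq:start}
    \Phi(p^1,t^1)\leq L(p^1)+6L(p^1)^2\leq2L(p^0)\leq\frac1{10}.
\end{equation}

\subsection*{The trace nibble phase}
We first check that $\Phi$ attains its infimum on $\Omega\times(0,\infty)^{\C}$. Take a minimizing sequence $(p^{(k)},t^{(k)})$ with $p^{(k)}\to p\in\Omega$. Let $e\in\C$ be alive at $p$. Since $w_e(p)\leq1/2$, it contains a vertex $v$ that is free at $p$. At every point we have
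\[
    \Phi\geq\psi_vw_{e-v}^2\,t_e^2+w_es_e^{-1/12}\,t_e^{-1/3},
\]
and along our sequence the coefficients of $t_e^2$ and $t_e^{-1/3}$ tend to positive limits. Hence $t_e^{(k)}$ stays in a compact subset of $(0,\infty)$. Passing to a subsequence, we may assume that $t_e^{(k)}\to t_e\in(0,\infty)$ for every $e$ that is alive at $p$. Set $t_e=1$ for the other constraints. Removing those other constraints from $\C$ cannot increase $\Phi(p^{(k)},t^{(k)})$, and the resulting values converge to $\Phi(p,t)$. So $(p,t)$ is a minimizer.

By \eqref{eq:start}, we have $\Phi(p,t)\leq2L(p^0)<1/8$. Lemma~\ref{lem:barrier} therefore shows that $w_e(p)<1/2$ for every $e\in\C$. In particular, all sufficiently small changes of the free coordinates keep the state in $\Omega$. If some constraint of $\C$ were alive, Lemma~\ref{lem:nibble} would contradict the minimality of $(p,t)$. Thus every constraint of $\C$ is dead at $p$.

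The function $F$ is multilinear, so the free coordinates can be set to $0$ or $1$, one at a time, without increasing it. Dead constraints remain dead, and the resulting coloring $x$ satisfies
\[
    F(x)\leq F(p)\leq\Phi(p,t)\leq2L(p^0).
\]
This proves Proposition~\ref{prop:main}.\qed

\subsection*{From constraints to colorings}
For a hypergraph $H$, write
\[
    \omega_r(H)=\sum_{e\in E(H)}r^{1-|e|}\,|e|^{-1/16}.
\]

\emph{Two colors.} Let $\C$ contain a red and a blue constraint for each edge, and take $F=0$ and $p^0\equiv1/2$. Both constraints on an edge $e$ have weight $2^{-|e|}$ and size $1+|e|/2$. So $L(p^0)\leq2^{1/16}\omega_2(H)$. Since $2^{1/16}<21/20$, Proposition~\ref{prop:main} shows that
\begin{equation}\label{eq:two}
    \omega_2(H)\leq\frac1{21}\quad\Longrightarrow\quad H\text{ is two-colorable}.
\end{equation}

\emph{Three colors.} Suppose that $\omega_3(H)\leq1/50$. Let $\C$ contain a red constraint for each edge, take $p^0\equiv1/3$, and let
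\[
    F(p)=\sum_{e\in E(H)}2^{1-|e|}\,|e|^{-1/16}\prod_{v\in e}(1-p_v).
\]
Then $F(p^0)=\frac23\omega_3(H)$. The constraint on $e$ has weight $3^{-|e|}$ and size $1+2|e|/3$, so
\[
    L(p^0)\leq\left(\frac23+\frac13\Bigl(\frac32\Bigr)^{1/16}\right)\omega_3(H)\leq\frac{1.01}{50}<\frac1{42}.
\]
Proposition~\ref{prop:main} provides a coloring $x$ with no red edge and with $F(x)\leq1/21$. If $H'$ is the subhypergraph induced by the blue vertices, then $F(x)=\omega_2(H')$. By \eqref{eq:two}, we can color $H'$ properly with two colors, and the red vertices form the third color class.

\emph{Any number of colors.} Suppose that $\omega_r(H)\leq1/50$, and write $r=r_1+\dots+r_m$ with each $r_i\in\{2,3\}$. Place each vertex independently into one of the sets $V_1,\dots,V_m$, choosing $V_i$ with probability $r_i/r$. The induced subhypergraphs $H[V_i]$ satisfy
\[
    \mathbb E\sum_{i=1}^m\omega_{r_i}(H[V_i])
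    =\sum_{e\in E(H)}|e|^{-1/16}\sum_{i=1}^mr_i^{1-|e|}\Bigl(\frac{r_i}r\Bigr)^{|e|}
    =\omega_r(H).
\]
Hence there is a partition with $\omega_{r_i}(H[V_i])\leq1/50$ for every $i$. By the two cases above, each $H[V_i]$ is $r_i$-colorable. Using disjoint palettes on the parts gives a proper $r$-coloring of $H$.

Finally, if all edges have size at least $n$, then $\omega_r(H)\leq n^{-1/16}q_r(H)$. Thus $f_r(n)\geq n^{1/16}/50$, and together with $f_r(n)=O_r(n^2)$ this completes the proof of Theorem~\ref{thm:main}.\qed

\section{Open problems and concluding remarks}\label{sec:remarks}

Since the cost function in Proposition~\ref{prop:main} is arbitrary, the proper coloring can be chosen at random so that no set of vertices is much more likely to be monochromatic than under fair coin flips.

\begin{corl}
If $\omega_2(H)\leq1/50$, then there is a probability distribution on the proper red--blue colorings of $H$ under which, for every $A\subseteq V(H)$ and each of the two colors, all vertices of $A$ receive that color with probability at most $4\cdot2^{-|A|}$.
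\end{corl}

\begin{proof}
Take $\C$ and $p^0$ as in the two-color case. Let $(\lambda_f)$ be any probability vector indexed by all constraints $f$ on $V(H)$, and put $F=\frac1{40}\sum_f\lambda_f2^{|f|}w_f$. Then $L(p^0)\leq\frac1{40}+\frac{2^{1/16}}{50}\leq\frac1{20}$. By Proposition~\ref{prop:main}, some proper coloring $x$ has $\sum_f\lambda_f2^{|f|}w_f(x)\leq4$. The minimax theorem gives the required distribution.
\end{proof}

The main remaining question is the correct exponent in Theorem~\ref{thm:main}, which for fixed $r$ lies between $1/16$ and $2$. Part of the loss in our argument comes from the term $2d_ud_v$ in \eqref{eq:offdiagonal}, which is significant when a few vertices account for much of $D_e$. Erd\H{o}s and Lov\'asz~\cite{EL75} suggested that the smallest non-two-colorable $n$-uniform hypergraph has about $n2^n$ edges. We propose the following non-uniform form of the corresponding lower bound.

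\begin{conj}
There is a constant $c>0$ such that every hypergraph $H$ with
\[
    \sum_{e\in E(H)}\frac{2^{-|e|}}{|e|}\leq c
\]
is two-colorable.
\end{conj}

\end{document}
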